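\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Rel}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Coarse homotopy equivalence of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

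\begin{abstract}
We show that a simply connected nilpotent Lie group need not be coarsely homotopy equivalent to a Euclidean space.

This follows from a rigidity theorem. For a large class of nilpotent groups $G$, with members in every step $s\geq 3$, each coarse homotopy equivalence from $G$ to a finitely generated group or a connected Lie group is a quasi-isometry. The metabelian members of the class are determined up to isomorphism, among simply connected nilpotent Lie groups, by their coarse homotopy type. This gives continuum many coarse homotopy types with the same asymptotic cone.

The main ingredient is a unique continuation property: a coarsely Lipschitz self-map of $G$ which is close to a quasi-isometry on one large ball is a quasi-isometry of the whole group.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we study nilpotent groups up to coarse homotopy equivalence. This relation goes back to Gromov \cite{Gro93} and to Higson and Roe \cite{HR94}. As for quasi-isometry, one asks for coarsely Lipschitz maps in both directions. Their compositions, however, only have to be joined to the identity by a proper homotopy through uniformly coarsely Lipschitz maps (Definition \ref{def:homotopy}). The relation preserves coarse cohomology and the $K$-theory of the Roe algebra, which makes it a basic tool for the coarse Baum--Connes conjecture.

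It is useful because it forgets so much. Every complete simply connected $n$-manifold of non-positive curvature is coarsely homotopy equivalent to $\R^n$. Hyperbolic groups, and more generally coarsely convex groups, are equivalent to the open cones over their boundaries \cite{HR94,HR95,FO20}. We will see that nilpotent groups can behave in the opposite way. We first review what is known about them, and state our results in Section \ref{sec:main}.

\subsection{The coarse homotopy classification}

Let $G$ be a simply connected solvable Lie group of dimension $n$ which has a lattice. Fukaya and Oguni \cite[\S7]{FO15} constructed a homeomorphism $G\to\R^n$ which is a coarse map. They showed that the resulting sphere at infinity computes the coarse $K$-homology of $G$ and the $K$-theory of its Roe algebra. So these invariants do not distinguish $G$ from $\R^n$. For many nilpotent groups, the radial construction used in non-positive curvature gives an actual equivalence.

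\begin{proposition}\label{prop:graded}
A simply connected nilpotent Lie group of dimension $n$ whose Lie algebra has a grading by positive integers is coarsely homotopy equivalent to $\R^n$.
\end{proposition}

This covers all Carnot groups, all groups of step at most $2$, and all groups of dimension at most $6$ (see \cite{Cor16} for gradings). It leaves the following question.

\begin{question}\label{q:main}
Is every simply connected nilpotent, or even solvable, Lie group coarsely homotopy equivalent to a Euclidean space? Can its identity map at least be deformed to a constant through uniformly coarsely Lipschitz maps?
\end{question}

The works above leave this open, although we have not found it formulated in print. To our knowledge, no two simply connected nilpotent Lie groups of the same dimension were known to be inequivalent in the sense of \cite{HR94}.

\subsection{From Pansu to Burago}

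Much more is known about quasi-isometries. Let $\gamma_j(\g)$ be the lower central series of the Lie algebra $\g$ of a simply connected nilpotent Lie group $G$. The \emph{associated Carnot group} $G_\infty$ has Lie algebra $\bigoplus_j\gamma_j(\g)/\gamma_{j+1}(\g)$, and $G$ is \emph{Carnot} if it is isomorphic to $G_\infty$.

\begin{theorem}[Pansu \cite{Pan83,Pan89}]\label{thm:pansu}
The asymptotic cone of $G$ is $G_\infty$, with a Carnot--Carath\'eodory metric. If two simply connected nilpotent Lie groups are quasi-isometric, their associated graded Lie algebras are isomorphic.
\end{theorem}

Shalom \cite{Sha04} and Sauer \cite{Sau06} went beyond the cone by inducing cohomology classes, and showed that the Betti numbers and the real cohomology algebra are quasi-isometry invariants; see also \cite{GK21,AY}. Mukherjee, Samanta and Thandar \cite{MST} related this induction to the maps that a quasi-isometry defines on the cone. Building on their work, Burago \cite{Bur} recently found a nilpotent Lie group with two lattices that are not bilipschitz equivalent, by excluding certain dilations as scaling limits of quasi-isometries.

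These results do not apply to a homotopy, whose intermediate maps may collapse some regions and not others.

\subsection{A rigidity theorem}\label{sec:main}

Put $V=\g/\gamma_2(\g)$, and let $\Rel\subset\Lambda^2V$ be the kernel of the bracket $\Lambda^2V\to\gamma_2(\g)/\gamma_3(\g)$. Following \cite{LOW}, we call $G/\gamma_3(G)$ \emph{ultrarigid} if $\dim V\geq2$ and the only elements of $\mathrm{GL}(V)$ preserving $\Rel$ are the scalars. Pansu observed that this is the generic behaviour in a suitable range of dimensions \cite{Pan89}. We write $G''$ for the second derived subgroup. The central result of the paper is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected nilpotent Lie group such that
\begin{equation}\tag{$*$}\label{hyp}
G/\gamma_3(G)\text{ is ultrarigid}\qquad\text{and}\qquad G/G''\text{ is not Carnot.}
\end{equation}
Let $Y$ be a geodesic metric space whose isometry group acts coboundedly. Then every coarse homotopy equivalence $G\to Y$ is a quasi-isometry.
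\end{theorem}

For instance, $Y$ may be any finitely generated group or connected Lie group. Groups satisfying \eqref{hyp} exist in every step $s\geq3$ (Section \ref{sec:examples}). They answer both parts of Question \ref{q:main} negatively, in the smallest step allowed by Proposition \ref{prop:graded}.

\begin{corollary}\label{cor:answer}
For each $n\geq21$ there is a closed $3$-step nilmanifold of dimension $n$ whose universal cover is not coarsely homotopy equivalent to a Euclidean space. The identity of this cover cannot be deformed to a constant through uniformly coarsely Lipschitz maps.
\end{corollary}

\subsection{Classification in the metabelian case}

For metabelian groups, which include all groups of step $3$, we obtain a dichotomy.

\begin{theorem}\label{thm:classification}
Let $G$ be a simply connected metabelian nilpotent Lie group such that $G/\gamma_3(G)$ is ultrarigid.
\begin{enumerate}
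\item If $G$ is Carnot, it is coarsely homotopy equivalent to a Euclidean space.
\item If $G$ is not Carnot, a simply connected nilpotent Lie group is coarsely homotopy equivalent to $G$ if and only if it is isomorphic to $G$. A finitely generated group is coarsely homotopy equivalent to $G$ if and only if it is virtually a lattice in $G$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:continuum}
There are simply connected $3$-step nilpotent Lie groups $G_t$, $t\in\R$, of dimension $21$, which have the same associated Carnot group and are pairwise not coarsely homotopy equivalent. For rational $t$ they have lattices.
\end{corollary}

By contrast, any two of the $G_t$ are $L^p$ orbit equivalent for some $p>1$, by a theorem of Delabie, Llosa Isenrich and Tessera \cite{DLT}.

\subsection{Obstruction to deforming the identity: unique continuation}

Theorem \ref{thm:main} rests on the fact that being a quasi-isometry of $G$ can be tested on a single ball. We call $f$ a \emph{$K$-map} if $d(f(x),f(y))\leq Kd(x,y)+K$ for all $x,y$.

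\begin{theorem}\label{thm:local}
Let $G$ satisfy \eqref{hyp}. For each $K\geq1$ there is $R>0$ with the following property. Let $f,f'\colon G\to G$ be $K$-maps such that $f$ is a quasi-isometric embedding and $d(f,f')\leq K$ on some ball of radius $R$. Then $f'$ has $R$-dense image, and $d(f'(x),f'(y))\geq \frac12d(x,y)-R$ for all $x,y\in G$.
\end{theorem}

To prove this, we show that a scaling limit of $K$-maps is either singular almost everywhere or a dilation by $\pm1$. There are three steps.

First, a Lipschitz self-map of $G_\infty$ cannot be singular on one set of positive measure and non-singular on another. This uses the Piola identity, a case of the pullback theorem of Kleiner, M\"uller and Xie \cite{KMX}.

Second, if a scaling limit is the dilation by $\lambda$, we find a Lipschitz map which is multiplication by $\lambda$ on the abelianisation, up to a small power of the distance. This is an improvement of flatness argument in the style of De Giorgi. The difficulty is that no lower bound on distances is available, so the map might degenerate at intermediate scales. We exclude this by a downward induction on the flatness.

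Third, we average the pulled back Maurer--Cartan form of the abelian extension $G/G''\to V$, and obtain an automorphism of $G/G''$ acting on $V$ by $\lambda$. The idea of inducing the cocycle of an extension and identifying it through a scaling limit was used for central extensions in \cite{DLT}, and averages of pulled back forms appear in \cite{AY}. Here the rate from the second step lets us recover the lower order terms of the bracket, which the scaling limit loses.

\subsection{Structure}
Section \ref{sec:background} contains background. Sections \ref{sec:carnot}, \ref{sec:rate} and \ref{sec:lifting} carry out the three steps. The main theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:examples} contains the examples and the proofs of Proposition \ref{prop:graded} and of the two corollaries. Section \ref{sec:questions} lists some questions. In Appendix \ref{app} we prove the facts about smoothing that we need.

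\subsection{Notation and conventions}
Balls $B(x,r)$ are closed. For a vector valued function $u$ we write $\osc_Bu$ for the diameter of $u(B)$. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on the groups and on the data fixed in the statement being proved. Elements of a Lie algebra act on functions as left-invariant vector fields. Finitely generated groups are identified with their Cayley graphs.

\section{Coarse homotopies and blow-downs}\label{sec:background}

This section fixes the definitions and recalls the results of Pansu that we use.

\begin{definition}\label{def:homotopy}
Let $X,Y$ be geodesic metric spaces. A \emph{deformation} from $h_0$ to $h_1$ is a family of maps $h_t\colon X\to Y$, $t\in[0,1]$, such that for some $K$:
\begin{enumerate}
\item[(a)] every $h_t$ is a $K$-map;
\item[(b)] for each bounded $B\subset X$ there is $\tau>0$ such that $d(h_t,h_{t'})\leq K$ on $B$ if $|t-t'|\leq\tau$.
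\end{enumerate}
It is a \emph{coarse homotopy} if moreover $\bigcup_th_t^{-1}(B')$ is bounded for each bounded $B'\subset Y$. A \emph{coarse map} is a $K$-map, for some $K$, under which preimages of bounded sets are bounded. A coarse map $f\colon X\to Y$ is a \emph{coarse homotopy equivalence} if there is a coarse map $g\colon Y\to X$ such that $gf$ and $fg$ are coarsely homotopic to the identity maps.
\end{definition}

\begin{remark}
This is the definition of \cite{HR94}, with continuity relaxed to (b) so that quasi-isometries are equivalences. A stricter notion uses coarse maps $h$ on cylinders $\{(x,t)\mid 0\leq t\leq p(x)\}$ with $p$ coarsely Lipschitz \cite{MNS}. Setting $h_t(x)=h(x,tp(x))$ then gives a coarse homotopy in our sense. Our rigidity statements therefore hold for that notion too. Proposition \ref{prop:graded} and Theorem \ref{thm:classification}(1) refer to Definition \ref{def:homotopy} only.
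\end{remark}

Let $G$ be simply connected nilpotent of step $s$, identified with $\g$ by the exponential map. Choose a splitting $\g=V_1\oplus\dots\oplus V_s$ with $\gamma_j(\g)=\bigoplus_{i\geq j}V_i$, and identify $V$ with $V_1$. An inner product making the $V_j$ orthogonal defines a left-invariant Riemannian metric $d$. The projection $\pi\colon G\to V$ is a homomorphism, and it maps each ball onto a ball of the same radius.

For $\lambda\in\R\setminus\{0\}$, the \emph{dilation} $\delta_\lambda$ is multiplication by $\lambda^j$ on $V_j$. Its determinant is $\lambda^Q$, where $Q=\sum_j j\dim V_j$. We regard $G_\infty$ as a group structure on the same vector space, with bracket $[\cdot,\cdot]_\infty$ and Carnot--Carath\'eodory metric $d_\infty$. Its open unit ball about $1$ is denoted by $U$. For $r\geq1$ put
\[
x*_ry=\delta_r^{-1}(\delta_rx\cdot\delta_ry),\qquad d_r(x,y)=\tfrac1r\,d(\delta_rx,\delta_ry).
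\]
As $r\to\infty$, the coefficients of the polynomial law $*_r$ converge to those of the law of $G_\infty$. Moreover $d_r\to d_\infty$ uniformly on compact sets, and the $d_r$-balls about $1$ of a given radius stay in a compact set \cite{Pan83,Bre14}.

Let $H$ be a second simply connected nilpotent Lie group with the same associated graded Lie algebra. We realise it on the same graded inner product space, so that $H_\infty=G_\infty$. Given $K$-maps $f_k\colon G\to H$, points $x_k\in G$ and radii $r_k\to\infty$, the Arzel\`a--Ascoli argument shows that a subsequence of the maps
\[
y\longmapsto\delta_{r_k}^{-1}\big(f_k(x_k)^{-1}f_k(x_k\,\delta_{r_k}y)\big)
\]
converges uniformly on compact sets to a $K$-Lipschitz map $F\colon G_\infty\to G_\infty$ with $F(1)=1$. We call $F$ a \emph{blow-down} of the $f_k$.

Pansu's differentiability theorem \cite{Pan89} says that, for a Lipschitz map $F\colon G_\infty\to G_\infty$ and almost every $x$, the maps
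\[
F^{x,t}(y)=\delta_t^{-1}\big(F(x)^{-1}F(x\,\delta_ty)\big)
\]
converge uniformly on compact sets, as $t\to0$, to a graded endomorphism $DF(x)$. We call $F$ \emph{singular} if $DF(x)$ is non-invertible for almost every $x$. A bilipschitz embedding is not singular. By the area formula \cite{Mag01}, the image of a singular map has measure zero.

The following two facts are proved in Appendix \ref{app}. Here $\adj$ denotes the adjugate of a linear map of the Lie algebra.

\begin{lemma}\label{lem:smoothing}
For each $K$ there is $K'$ such that every $K$-map $G\to H$ is at distance at most $K'$ from a smooth $K'$-Lipschitz map.
\end{lemma}

\begin{lemma}[Piola identity]\label{lem:piola}
Let $F\colon G_\infty\to G_\infty$ be Lipschitz and let $X\in V$. The vector field given in the left-invariant frame by $x\mapsto\adj(DF(x))X$ has zero distributional divergence.
\end{lemma}

\emph{In Sections \ref{sec:carnot}--\ref{sec:lifting} we assume that $G/\gamma_3(G)$ is ultrarigid and that $H_\infty=G_\infty$.} In particular $s\geq2$.

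\section{Lipschitz maps of the Carnot group}\label{sec:carnot}

In this section we show that a non-singular Lipschitz self-map of $G_\infty$ is a dilation, up to translation. We begin with two consequences of ultrarigidity.

\begin{lemma}\label{lem:ultra}
\begin{enumerate}
\item A graded endomorphism of $G_\infty$ is a dilation or has a kernel of dimension at least $2$.
\item Let $\Omega\subset G_\infty$ be open and connected. Let $u\colon\Omega\to V$ be continuous and $\nu\colon\Omega\to\R$ be locally bounded and measurable. If $Xu=\nu X$ as distributions for all $X\in V$, then $\nu$ is almost everywhere equal to a constant $\nu_0$, and $u-\nu_0\pi$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the endomorphism is invertible on $V$, then it preserves $\Rel$. It is therefore scalar on $V$, and so it is a dilation. Otherwise it kills some $X\in V\setminus\{0\}$, and hence also $[X,V]_\infty\subset V_2$. This subspace is non-zero. Indeed, if $X\wedge V\subset\Rel$, then the transvections $Y\mapsto Y+\ell(Y)X$, with $\ell\in V^*$ and $\ell(X)=0$, would preserve $\Rel$.

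(2) Let $\rho=\sum_iX_i\wedge Y_i\in\Rel$. Then
\[
0=\sum_i[X_i,Y_i]_\infty u=\sum_i\big((X_i\nu)Y_i-(Y_i\nu)X_i\big).
\]
Applying $\ell\in V^*$, we see that the contraction $\iota_\ell\rho\in V$ annihilates $\nu$. These contractions span a subspace $V'$ with $\Rel\subset\Lambda^2V'$. Every element of $\mathrm{GL}(V)$ fixing $V'$ pointwise preserves $\Rel$, so $V'=V$. Since $V$ generates the Lie algebra, $\nu$ is constant. The same then holds for $u-\nu_0\pi$, which is also annihilated by $V$.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
A Lipschitz map $F\colon G_\infty\to G_\infty$ with $F(1)=1$ is singular or is a dilation.
\end{proposition}

\begin{proof}
Where $DF(x)$ is invertible, write $DF(x)=\delta_{\lambda(x)}$, and put $\lambda(x)=0$ elsewhere. The adjugate of a linear map of corank at least $2$ is zero. So Lemma \ref{lem:ultra}(1) gives
\[
\adj(DF(x))X=\lambda(x)^{Q-1}X
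\]
for all $X\in V$ and almost every $x$. By Lemma \ref{lem:piola}, $X(\lambda^{Q-1})=0$ for all $X\in V$. Hence $\lambda^{Q-1}$ is almost everywhere constant.

If the constant is zero, $F$ is singular. If not, $X(\pi F)=\lambda X$ almost everywhere for all $X\in V$. This also holds distributionally, because $\pi F$ is Lipschitz along the orbits of $X$. By Lemma \ref{lem:ultra}(2), $\lambda$ is constant and $\pi F=\lambda\pi$. A Lipschitz curve in $G_\infty$ is determined by its initial point and its projection to $V$. Thus $F=\delta_\lambda$.
\end{proof}

The two alternatives can be told apart on the unit ball.

\begin{corollary}\label{cor:gap}
For $K\geq1$ and $c>0$ there is $\eps(K,c)>0$ with the following property. If $F\colon G_\infty\to G_\infty$ is $K$-Lipschitz, $F(1)=1$, and $\osc_U(\pi F-\mu\pi)\leq\eps(K,c)$ for some $\mu$ with $|\mu|\geq c$, then $F$ is a dilation.
\end{corollary}

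\begin{proof}
Otherwise there are singular $K$-Lipschitz maps $F_k$ fixing $1$, and numbers $|\mu_k|\geq c$, with $\osc_U(\pi F_k-\mu_k\pi)\to0$. The $\mu_k$ are bounded, so we may assume that $\mu_k\to\mu\neq0$ and that $F_k\to F$ uniformly on compact sets. Then $\pi F=\mu\pi$ on $U$, and $F=\delta_\mu$ by Proposition \ref{prop:dichotomy}. By stability of the Brouwer degree, the image of $F_k$ contains an open set for large $k$. This contradicts the area formula.
\end{proof}

\section{A rate of convergence to the blow-down}\label{sec:rate}

The aim of this section is to turn convergence to a dilation into an estimate with a small power error. Throughout we put
\[
\alpha=\frac1{s+1}\leq\frac13,\qquad L=2^{s+1},\qquad\text{so that}\qquad L^\alpha=2,\quad L^{1-\alpha}=L/2.
\]
Loops are piecewise smooth. In exponential coordinates $(p,q)\in V_1\oplus V_2$ on $G/\gamma_3(G)$, the form $dq-\frac12[p,dp]_\infty$ is left-invariant. Hence every loop $\sigma$ in $G$, and likewise in $H$, satisfies
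\begin{equation}\label{eq:loop}
\Big|\oint_\sigma[\pi,d\pi]_\infty\Big|\lesssim\operatorname{length}(\sigma).
\end{equation}
We first study the linearisation of this constraint. A \emph{polygon} is a finite concatenation of segments $t\mapsto y\exp(tX)$ with $X\in V$.

\begin{lemma}\label{lem:exact}
Let $u\colon U\to V$ be continuous. Suppose that $\oint_\sigma[u,d\pi]_\infty=0$ for each closed polygon $\sigma$ of $G_\infty$ which lies in $U$ and has length less than $1$. Then $u-\nu\pi$ is constant for some $\nu\in\R$.
\end{lemma}

\begin{proof}
On any smaller ball, the hypothesis passes to the mollifications $y\mapsto\int\psi(g)u(gy)\,dg$, for $\psi$ supported close enough to $1$. So it suffices to treat smooth $u$, on such a ball.

Fix $y$ and define $T\in\operatorname{End}(V)$ by $TX=(Xu)(y)$. Let $\rho\in\Rel$. The free $s$-step nilpotent Lie group on $V$ is generated by $\exp V$, so it contains a polygon from $1$ to $\exp\rho$. The image $\sigma$ of this polygon in $G_\infty$ is closed, and $p=\pi\sigma$ satisfies $\frac12\oint p\wedge dp=\rho$. As $t\to0$,
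\[
0=\oint_{y\,\delta_t\sigma}[u,d\pi]_\infty=t^2\oint[Tp,dp]_\infty+O(t^3).
\]
Thus $\oint Tp\wedge dp\in\Rel$. Integration by parts identifies this element with
\[
\frac12\oint(Tp\wedge dp+p\wedge T\,dp),
\]
which is the image of $\rho$ under $T$ acting as a derivation. So $e^{tT}$ preserves $\Rel$ for all $t$, and $T$ is a scalar $\nu(y)$. Now apply Lemma \ref{lem:ultra}(2).
\end{proof}

\begin{lemma}\label{lem:linear}
For each $\theta>0$ there is $\kappa>0$ with the following property. Let $r\geq1/\kappa$, let $B(x,r)\subset G$, and let $u\colon B(x,r)\to V$ satisfy
\[
|u(y)-u(z)|\leq\Big(\frac{d(y,z)}r\Big)^{\alpha}\qquad\text{and}\qquad\Big|\oint_\sigma[u,d\pi]_\infty\Big|\leq\kappa r
\]
for all $y,z\in B(x,r)$ and all loops $\sigma$ in $B(x,r)$ of length at most $r$. Then there is $\nu\in\R$ with $\osc_{B(x,r/2)}(u-\nu\pi)\leq\theta$.
\end{lemma}

\begin{proof}
Take counterexamples $u_k$ with $\kappa=1/k$, radii $r_k\geq k$, $x=1$ and $u_k(1)=0$. A subsequence of $u_k\circ\delta_{r_k}$ converges, uniformly on compact subsets of $U$, to a continuous function $u$.

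Let $\sigma$ be a polygon as in Lemma \ref{lem:exact}. Consider the polygons for the laws $*_{r_k}$ with the same initial point and the same increments. They converge uniformly to $\sigma$. They have the same projection to $V$ as $\sigma$, and their $d_{r_k}$-length is the length of $\sigma$. Close them up by $d_{r_k}$-geodesics, whose lengths tend to zero. Applying the hypothesis to these loops and passing to the limit gives $\oint_\sigma[u,d\pi]_\infty=0$.

By Lemma \ref{lem:exact}, $u-\nu\pi$ is constant for some $\nu$. Hence the oscillation of $u_k-(\nu/r_k)\pi$ on $B(1,r_k/2)$ tends to zero, a contradiction.
\end{proof}

\begin{definition}
A ball $B(x,r)\subset G$ is \emph{$(\mu,M)$-flat} for $f\colon G\to H$ if
\[
\osc_{B(x,r)}(\pi f-\mu\pi)\leq Mr.
\]
\end{definition}

\begin{proposition}\label{prop:flat}
Let $K\geq1$ and $c>0$. There are $\eps_0\in(0,1]$ and $A\geq1$ such that the following holds for each smooth $K$-Lipschitz map $f\colon G\to H$. Suppose that $B(x,r)$ is $(\mu,M)$-flat, where
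\[
Ar^{\alpha-1}\leq M\leq\eps_0\qquad\text{and}\qquad|\mu|\geq2c-4M.
\]
Then $B(x,r/L)$ is $(\mu',M/2)$-flat for some $\mu'$ with $|\mu'-\mu|\leq LM$.
\end{proposition}

\begin{proof}
Put $\eps_0=\min\{1,c/4,\eps(K,c)\}$. The hypotheses give $c\leq|\mu|\leq2K$ and $r\geq A$. The bound on $|\mu'-\mu|$ is automatic, since the two flatness inequalities imply
\[
\frac{2r}L|\mu'-\mu|\leq Mr+\frac{Mr}{2L}.
\]
Put $C_1=18K/\eps_0$, and let $\kappa$ be given by Lemma \ref{lem:linear} for $\theta=1/(2LC_1)$. Assume that $A\geq\max\{1,2/\kappa\}$.

Steps 1 and 2 find $M_*\in(0,\eps_0]$, independent of $A$, such that the assertion for a value $M\leq M_*$ follows from the assertion for all values in $[2M,\eps_0]$. Step 3 chooses $A$ so that it holds for all values in $[M_*,\eps_0]$. It then holds on $[2^{-n}M_*,\eps_0]$ for every $n$, by induction.

\smallskip
\emph{Step 1: a H\"older estimate.} Assume the assertion for all values in $[2M,\eps_0]$, and put $u=\pi f-\mu\pi$. This function is $3K$-Lipschitz. Fix $y\in B(x,r/2)$ and set
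\[
r_j=L^{-j}r/2,\qquad M_j=2M(L/2)^j\qquad(j\geq0).
\]
Then $M_jr_j=2^{-j}Mr$ and $Ar_j^{\alpha-1}\leq M_j$.

We claim that, as long as $M_j\leq\eps_0$, the ball $B(y,r_j)$ is $(\mu_j,M_j)$-flat for some $\mu_j$ with $|\mu_j-\mu|\leq4(M_j-M)$. For $j=0$, take $\mu_0=\mu$. If the claim holds for $j$, then $|\mu_j|\geq2c-4M_j$, so the assertion for $M_j$ applies. It shows that $B(y,r_{j+1})$ is $(\mu_{j+1},M_{j+1})$-flat, with
\[
|\mu_{j+1}-\mu|\leq4(M_j-M)+LM_j\leq4(M_{j+1}-M).
\]
This proves the claim.

Thus $\osc_{B(y,r_j)}u\leq9M_jr_j$ if $M_j\leq\eps_0$. If $M_j>\eps_0$, then $\osc_{B(y,r_j)}u\leq6Kr_j\leq(6K/\eps_0)M_jr_j$. In both cases the oscillation is at most $C_12^{-j-1}Mr$. Since $(2r_{j+1}/r)^\alpha=2^{-j-1}$, we obtain
\begin{equation}\label{eq:holder}
|u(y)-u(z)|\leq C_1Mr\Big(\frac{d(y,z)}{r/2}\Big)^\alpha\qquad\text{for }y,z\in B(x,r/2).
\end{equation}
For $d(y,z)>r/2$, this follows directly from the flatness of $B(x,r)$.

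\smallskip
\emph{Step 2: the quadratic term is negligible.} Let $\sigma$ be a loop in $B(x,r/2)$ of length at most $r/2$, parametrised by arclength. Expanding $\pi f=\mu\pi+u$ and integrating by parts gives
\begin{equation}\label{eq:expand}
\oint_\sigma[\pi f,d(\pi f)]_\infty=\mu^2\oint_\sigma[\pi,d\pi]_\infty+2\mu\oint_\sigma[u,d\pi]_\infty+\oint_\sigma[u,du]_\infty.
\end{equation}
By \eqref{eq:loop}, the first two integrals are $\lesssim r$. Moreover $r\leq M^{1/(1-\alpha)}r^2$, because $r^{\alpha-1}\leq M$.

We estimate the last integral by dyadic subdivision, as for Young integrals. It is the limit of the sums $\sum_i[u(\sigma(t_i)),u(\sigma(t_{i+1}))]_\infty$ over dyadic partitions. The coarsest sum is zero. Inserting a value $m$ between consecutive values $a,b$ changes the sum by $[m-a,b-m]_\infty$. Using both \eqref{eq:holder} and the Lipschitz bound, we get
\[
\Big|\oint_\sigma[u,du]_\infty\Big|\lesssim r^2\sum_{j\geq1}\min\big\{M^22^{(1-2\alpha)j},\,2^{-j}\big\}\lesssim M^{1/(1-\alpha)}r^2.
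\]
For the second inequality, split the sum into two geometric series at $2^{-j}=M^{1/(1-\alpha)}$.

Since $|\mu|\geq c$, equation \eqref{eq:expand} now gives
\[
\Big|\oint_\sigma[u,d\pi]_\infty\Big|\leq C_2M^{1/(1-\alpha)}r^2,
\]
with $C_2$ independent of $A$. Choose $M_*$ so that $C_2M_*^{\alpha/(1-\alpha)}\leq\kappa C_1/2$. For $M\leq M_*$, Lemma \ref{lem:linear} applies to $u/(C_1Mr)$ on $B(x,r/2)$. It yields $\nu$ with
\[
\osc_{B(x,r/4)}(u-\nu\pi)\leq\theta C_1Mr=\frac{Mr}{2L}.
\]
So $B(x,r/L)$ is $(\mu+\nu,M/2)$-flat.

\smallskip
\emph{Step 3: the start of the induction.} Suppose that no $A$ works for all $M\in[M_*,\eps_0]$. Then there are counterexamples $f_k$, $B(x_k,r_k)$, $\mu_k$ with $r_k\to\infty$. Pass to a subsequence with a blow-down $F$ and with $\mu_k\to\mu$. We have $|\mu|\geq c$ and $\osc_U(\pi F-\mu\pi)\leq\eps_0$. By Corollary \ref{cor:gap}, $F=\delta_{\mu'}$ for some $\mu'$. Hence $B(x_k,r_k/L)$ is $(\mu',M_*/2)$-flat for large $k$, a contradiction.
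\end{proof}

\begin{corollary}\label{cor:rate}
Suppose that $\delta_\lambda$ is a blow-down of $K$-maps $G\to H$. Then there are a smooth Lipschitz map $f\colon G\to H$ and a constant $C$ such that
\[
\osc_{B(y,r)}(\pi f-\lambda\pi)\leq Cr^\alpha\qquad\text{for all }y\in G\text{ and }r\geq1.
\]
\end{corollary}

\begin{proof}
After smoothing and translating, we have smooth $K'$-Lipschitz maps $f_k$ with $f_k(1)=1$, for which $B(1,R_k)$ is $(\lambda,\eta_k)$-flat, where $R_k\to\infty$ and $\eta_k\to0$. Let $\eps_0$ and $A$ be given by Proposition \ref{prop:flat} for $K'$ and $c=|\lambda|/4$. Fix $y\in B(1,R_k/2)$ and put
\[
r_j=L^{-j}R_k/2,\qquad M_j=2^{1-j}\eta_k+Ar_j^{\alpha-1}.
\]
Then $M_{j+1}\geq M_j/2$ and $\sum_{i\leq j}M_i\leq4\eta_k+2Ar_j^{\alpha-1}$. There is $r_*\geq1$ such that, for large $k$, this sum is at most $\min\{\eps_0,|\lambda|/(2L)\}$ whenever $r_j\geq r_*$.

For these $j$, Proposition \ref{prop:flat} shows inductively that $B(y,r_j)$ is $(\mu_j,M_j)$-flat, with
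\[
|\mu_j-\lambda|\leq L\sum_{i<j}M_i\leq|\lambda|/2.
\]
Hence $\osc_{B(y,r_j)}(\pi f_k-\lambda\pi)\lesssim\eta_kr_j+r_j^\alpha$. Comparing $r$ with the smallest $r_j\geq\max\{r,r_*\}$, we get
\[
\osc_{B(y,r)}(\pi f_k-\lambda\pi)\lesssim\eta_kr+r^\alpha\qquad\text{for }1\leq r\leq R_k/2.
\]
A locally uniform limit of a subsequence of the $f_k$ therefore satisfies the required estimate. Smoothing it by Lemma \ref{lem:smoothing} only changes $C$.
\end{proof}

\section{Obstructions from abelian extensions}\label{sec:lifting}

We now use the rate in Corollary \ref{cor:rate} to pass from a blow-down to a homomorphism.

\begin{proposition}\label{prop:lift}
Suppose that $\delta_\lambda$ is a blow-down of $K$-maps $G\to H$. Then there is a Lie algebra homomorphism $\g\to\h/\h''$ which induces multiplication by $\lambda$ on $V$.
\end{proposition}

\begin{proof}
Write $\mathfrak m=\h/\h''=V\oplus\mathfrak a$, where $\mathfrak a=[\mathfrak m,\mathfrak m]$ is abelian. Let $f$ be the map of Corollary \ref{cor:rate}, composed with the projection $H\to H/H''$. Put $u=\pi f-\lambda\pi$.

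Fix a smooth compactly supported probability density $\chi$ on $G$, and put $\chi_r=r^{-Q}\chi\circ\delta_r^{-1}$ for $r\geq1$. This is a probability density supported in a ball of radius $\lesssim r$. The map $\delta_r^{-1}$ sends the left-invariant field $X\in V_j$ to $r^{-j}$ times the corresponding field for $*_r$. These fields are uniformly bounded on the support of $\chi$. Hence
\begin{equation}\label{eq:kernel}
\int_G|X\chi_r|\lesssim|X|/r\qquad(X\in\g).
\end{equation}
It follows that $u_r(x)=\int u(y)\chi_r(y^{-1}x)\,dy$ satisfies
\[
|u_r-u|\lesssim r^\alpha\qquad\text{and}\qquad|du_r|\lesssim r^{\alpha-1}.
\]

Put $w=u_r-u$ and $f_r=f\cdot\exp(w)$, so that $\pi f_r=\lambda\pi+u_r$. The pullback by $f_r$ of the left Maurer--Cartan form is
\[
\omega_r=e^{-\ad w}(f^{-1}df)+\sum_{i\geq0}\frac{(-\ad w)^i}{(i+1)!}\,dw.
\]
The forms $f^{-1}df$ and $dw$ are bounded independently of $r$, and $(\ad w)^s=0$. Thus $|\omega_r|\lesssim r^{(s-1)\alpha}$. We decompose
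\[
\omega_r=\Lambda+du_r+\xi_r,
\]
where $\Lambda=\lambda\pi\colon\g\to V\subset\mathfrak m$ is constant in the left-invariant frame, and $\xi_r$ takes values in $\mathfrak a$. The choice $\alpha=1/(s+1)$ gives
\[
|du_r|\,(1+|\omega_r|)\lesssim r^{s\alpha-1}=r^{-\alpha}.
\]

For $X,Y$ in a fixed basis of $\g$, the Maurer--Cartan equation reads
\[
\omega_r([X,Y])=[\omega_r(X),\omega_r(Y)]+X\omega_r(Y)-Y\omega_r(X).
\]
Integrate it against $\chi_t$, with $r$ fixed and $t\to\infty$. The last two terms contribute $o(1)$, by integration by parts and \eqref{eq:kernel}. Along a subsequence, the averages $\int\xi_r\chi_t$ converge to some $\bar\xi_r\in\Hom(\g,\mathfrak a)$. Since $\mathfrak a$ is abelian and $\Lambda[X,Y]=0$, we obtain
\[
\bar\xi_r[X,Y]-[\Lambda X,\bar\xi_rY]-[\bar\xi_rX,\Lambda Y]=[\Lambda X,\Lambda Y]+O(r^{-\alpha}).
\]

The left hand side is the image of $\bar\xi_r$ under a fixed linear map between finite-dimensional spaces. The range of this map is closed. Letting $r\to\infty$, we find $\xi\in\Hom(\g,\mathfrak a)$ which solves the equation with no error term. Then $\Lambda+\xi$ is the required homomorphism.
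\end{proof}

\begin{corollary}\label{cor:blowdowns}
If $G$ satisfies \eqref{hyp}, then each blow-down of $K$-maps $G\to G$ is singular or equal to $\delta_{\pm1}$.
\end{corollary}

\begin{proof}
A non-singular blow-down is a dilation $\delta_\lambda$, by Proposition \ref{prop:dichotomy}. Proposition \ref{prop:lift} gives an endomorphism of $\g/\g''$ acting by $\lambda^j$ on the $j$-th quotient of the lower central series. If $|\lambda|\neq1$, these numbers are distinct, and the eigenspaces form a Carnot grading of $\g/\g''$. This contradicts \eqref{hyp}.
\end{proof}

\section{Rigidity under coarse homotopy}\label{sec:proofs}

With the blow-downs classified, we can prove the main theorems.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $\eps=\eps(K,1)$. Call a ball \emph{good} for a map if it is $(1,\eps)$-flat or $(-1,\eps)$-flat. We claim that there is $R>0$ with the following property. If $f,f'$ are $K$-maps, $r\geq R$, the ball $B(x,r)$ is good for $f$, and $d(f,f')\leq K$ on $B(x,r)$, then:
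\begin{enumerate}
\item $B(y,r')$ is good for $f'$ whenever $d(x,y)\leq r$ and $r/2\leq r'\leq2r$;
\item $d(f'(x),f'(y))\geq r/2$ whenever $d(x,y)=r$;
\item each point of $B(f'(x),r)$ is within $r/2$ of $f'(G)$.
\end{enumerate}
Otherwise take counterexamples with $r_k\to\infty$, and pass to a subsequence along which the $f'_k$ have a blow-down $F$. For one choice of sign, $\osc_U(\pi F\mp\pi)\leq\eps$. So $F$ is a dilation by Corollary \ref{cor:gap}, and $F=\delta_{\pm1}$ by Corollary \ref{cor:blowdowns}. In particular $F$ is a surjective isometry with $\pi F=\pm\pi$. The convergence is uniform on compact sets, so (1)--(3) hold for large $k$. This proves the claim.

Suppose that some ball of radius at least $R$ is good for a $K$-map $h$. Applying (1) repeatedly with $f=f'=h$, we see that all balls of radius at least $R$ are good for $h$. By (2), $d(h(x),h(y))\geq\frac12d(x,y)-R$ for all $x,y$.

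The image of $h$ is also $R$-dense. Indeed, suppose that $D=d(z,h(G))\geq R$. Choose $x$ with $d(z,h(x))\leq3D/2$. Then (3), with $r=3D/2$, gives $D\leq3D/4$, which is absurd.

Now let $f,f'$ be as in the theorem. A blow-down of $f$ is a bilipschitz embedding, so it equals $\delta_{\pm1}$. Hence some large ball is good for $f$, and therefore every ball of radius $R$ is. By (1), the ball on which $d(f,f')\leq K$ is good for $f'$. The two preceding paragraphs, applied to $h=f'$, finish the proof.
\end{proof}

\begin{corollary}\label{cor:deformation}
Let $G$ satisfy \eqref{hyp} and let $h_t\colon G\to G$ be a deformation. If $h_0$ is a quasi-isometry, then so is $h_1$.
\end{corollary}

\begin{proof}
Let $K\geq1$ be a constant for the deformation, and let $R$ be given by Theorem \ref{thm:local}. Choose $0=t_0<\dots<t_n=1$ with $d(h_{t_i},h_{t_{i+1}})\leq K$ on $B(1,R)$. Now apply the theorem $n$ times.
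\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\colon G\to Y$ be a coarse homotopy equivalence, with homotopy inverse $g$. By Corollary \ref{cor:deformation}, $gf$ is a quasi-isometry. Hence $f$ is a quasi-isometric embedding. It remains to show that its image is coarsely dense.

For an isometry $\tau$ of $Y$, put $f_\tau=g\tau f$. This is a $K$-map of $G$, with $K$ independent of $\tau$. A deformation from $\mathrm{id}_Y$ to $fg$ gives a deformation from $gf$ to
\[
g\tau^{-1}(fg)\tau f=f_{\tau^{-1}}f_\tau.
\]
So $f_{\tau^{-1}}f_\tau$ is a quasi-isometry, and $f_\tau$ is a quasi-isometric embedding. By Theorem \ref{thm:local}, applied to the pair $(f_\tau,f_\tau)$, the image of $f_\tau$ is $R$-dense, with $R$ independent of $\tau$.

Thus $\tau f(G)$ meets the bounded set $P=g^{-1}(B(1,R+1))$ for every $\tau$. By coboundedness, $P$ lies in a bounded set $P'$ which meets every orbit of the isometry group. Given $y\in Y$, choose $\tau$ with $\tau y\in P'$. Then
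\[
d(y,f(G))=d(\tau y,\tau f(G))\leq\operatorname{diam}P'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Part (1) is a case of Proposition \ref{prop:graded}, proved below. In part (2) the ``if'' statements are clear, and $G$ satisfies \eqref{hyp}.

Let $H$ be a simply connected nilpotent Lie group which is coarsely homotopy equivalent to $G$. By Theorem \ref{thm:main} there is a quasi-isometry $H\to G$, and by Theorem \ref{thm:pansu} we may assume that $H_\infty=G_\infty$. A blow-down of this quasi-isometry is a dilation, by Proposition \ref{prop:dichotomy}. Proposition \ref{prop:lift}, with $G$ and $H$ exchanged, gives a homomorphism $\h\to\g/\g''=\g$. It is onto the abelianisation, hence onto. As the dimensions agree, it is an isomorphism.

A finitely generated group which is coarsely homotopy equivalent to $G$ is quasi-isometric to $G$, so it has polynomial growth. By the theorems of Gromov \cite{Gro81} and Malcev \cite{Mal51}, it has a finite index subgroup which is a cocompact lattice in a simply connected nilpotent Lie group $H$. The previous paragraph gives $H\cong G$.
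\end{proof}

\section{Explicit examples}\label{sec:examples}

In this section we construct groups satisfying \eqref{hyp}, and then treat positively graded groups.

\subsection{Rigid groups}

Let $V$ have basis $X_1,\dots,X_7$, with indices modulo $7$, and dual basis $x_1,\dots,x_7$. Put
\[
E=\{13,14,15,16,26,35,47\},\qquad\rho_0=\sum_{ij\in E}X_i\wedge X_j.
\]
Let $\Rel\subset\Lambda^2V$ be spanned by $\rho_0$ and the seven elements $X_i\wedge X_{i+1}$.

\begin{lemma}\label{lem:example}
Every $T\in\mathrm{GL}(V)$ preserving $\Rel$ is scalar.
\end{lemma}

\begin{proof}
Let $\omega=a\rho_0+\sum_ic_iX_i\wedge X_{i+1}$ be decomposable, that is, $\omega\wedge\omega=0$. The coefficient of $X_2\wedge X_4\wedge X_6\wedge X_7$ in $\omega\wedge\omega$ is $-2a^2$, so $a=0$. The remaining equations say that $c_ic_j=0$ whenever the corresponding edges of the $7$-cycle are disjoint. Hence the decomposable elements of $\Rel$ form the union of the seven planes
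\[
P_i=X_i\wedge\langle X_{i-1},X_{i+1}\rangle.
\]

The map $T$ permutes these planes. We have $\R X_i=\{X\mid X\wedge P_i=0\}$, and two distinct planes meet non-trivially exactly when their indices are adjacent. So $TX_i=t_iX_{\sigma(i)}$ for a symmetry $\sigma$ of the cycle. Then $T\rho_0$ involves no edge of the cycle, so it is a multiple of $\rho_0$. Thus $\sigma$ preserves the graph $E$.

The vertex $1$ is the only vertex of degree $4$ in $E$. The reflection fixing it sends $35$ to $46\notin E$. So $\sigma$ is trivial, and $t_it_j$ takes the same value on all edges of $E$. Since $E$ connects all seven vertices and contains the triangle $135$, the $t_i$ are equal.
\end{proof}

Let $V_2=\Lambda^2V/\Rel$, which has dimension $13$. The form $x_2\wedge x_4$ vanishes on $\Rel$, so it defines a functional $\ell$ on $V_2$. For $t\in\R$, define an antisymmetric bracket on $\g_t=V\oplus V_2\oplus\R Z$ by
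\begin{align*}
[X,Y]&=(X\wedge Y\bmod\Rel)+(x_5\wedge x_6+t\,x_6\wedge x_7)(X,Y)\,Z&&(X,Y\in V),\\
[X,W]&=x_2(X)\,\ell(W)\,Z&&(X\in V,\ W\in V_2),
\end{align*}
with $Z$ central and $[V_2,V_2]=0$. The Jacobi identity reduces to $x_2\wedge x_2\wedge x_4=0$. Let $G_t$ be the corresponding simply connected group. It has dimension $21$ and step $3$, so it is metabelian. Its associated Carnot group does not depend on $t$.

\begin{lemma}\label{lem:family}
Each $G_t$ satisfies \eqref{hyp}, and the $G_t$ are pairwise non-isomorphic.
\end{lemma}

\begin{proof}
The quotient $G_t/\gamma_3(G_t)$ is ultrarigid by Lemma \ref{lem:example}. So an isomorphism $\Phi\colon\g_t\to\g_{t'}$ satisfies $\Phi X_i\in\lambda X_i+\gamma_2(\g_{t'})$ for some $\lambda\neq0$. In $\g_t$ we have
\[
[X_2,[X_2,X_4]]=Z,\qquad[X_5,X_6]=Z,\qquad[X_6,X_7]=tZ.
\]
In both algebras, $X_5,X_6,X_7$ commute with $\gamma_2$. The first two relations therefore give $\Phi Z=\lambda^3Z=\lambda^2Z$, so $\lambda=1$. The third then gives $t=t'$. In particular every automorphism of $\g_t$ acts trivially on $V$, so $G_t$ is not Carnot.
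\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:answer} and \ref{cor:continuum}]
For rational $t$ the structure constants are rational, so $G_t$ has a lattice \cite{Mal51}. Corollary \ref{cor:continuum} now follows from Lemma \ref{lem:family} and Theorem \ref{thm:classification}.

By Corollary \ref{cor:deformation}, the identity of $G_0$ cannot be deformed to a constant. The same holds for $G_0\times\R^{n-21}$, of which $G_0$ is a Lipschitz retract. On the other hand, suppose that $f$ is a coarse homotopy equivalence to a Euclidean space, with homotopy inverse $g$. Then the identity deforms to $gf$, which deforms to a constant through the maps $x\mapsto g(tf(x))$. So $G_0\times\R^{n-21}$ admits no such equivalence.
\end{proof}

\begin{remark}
With the same $\Rel$, condition \eqref{hyp} holds for generic cubic terms, in every step $s\geq3$. Let $\mathfrak f=\bigoplus_j\mathfrak f_j$ be the free $s$-step nilpotent Lie algebra on $V$. For $b\in\Hom(\Rel,\mathfrak f_3)$, let $\g$ be its quotient by the relations $\rho+b(\rho)$, $\rho\in\Rel$.

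If $\g/\g''$ is Carnot, so is $\g/\gamma_4(\g)$. The relations $\Rel$ then hold there for generators $X+e(X)$, for some $e\in\Hom(V,\mathfrak f_2)$. So $e$ determines $b$ modulo $\Hom(\Rel,[V,\Rel])$. This confines $b$ to a subspace of dimension at most $7\cdot21+8\cdot56=595$ in a space of dimension $8\cdot112=896$.

The step is exactly $s$ for generic $b$. To see this, map $\mathfrak f$ to the free $s$-step nilpotent Lie algebra on two generators. Send $X_2,X_4$ to the generators, and $X_1,X_3,X_5,X_6,X_7$ to zero. This kills $\Rel$, so the step is $s$ whenever $b$ takes values in the kernel. Those $b$ already form a space of dimension $8\cdot110>595$. We only use this subspace, and genericity within it, to obtain examples of each exact step $s\geq3$.
\end{remark}

\subsection{Positively graded groups}

\begin{proof}[Proof of Proposition \ref{prop:graded}]
Let $\g=\g_1\oplus\dots\oplus\g_w$ be the grading, and choose an inner product making it orthogonal. For $t\geq0$, let $\Delta_t$ be the endomorphism acting by $t^j$ on $\g_j$. It is $t$-Lipschitz for $t\leq1$ and $t^w$-Lipschitz for $t\geq1$. Each $x\neq1$ is uniquely of the form $\Delta_{N(x)}\sigma(x)$, where $N(x)>0$ and $\sigma(x)$ lies in the unit sphere of $\g=\R^n$. The maps $N$ and $\sigma$ are smooth.

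Define homeomorphisms $f\colon G\to\R^n$ and $g\colon\R^n\to G$, preserving the origin, by
\[
f(x)=N(x)\sigma(x),\qquad g(r\sigma)=\Delta_{r^{1/w}}\sigma\quad(r>0,\ |\sigma|=1).
\]
For $r\geq1$ we have $f=r\,(f\circ\Delta_{1/r})$ and $g(ry)=\Delta_{r^{1/w}}g(y)$. So both maps have bounded derivative outside a compact set, and they are coarse maps.

Put $h_t(1)=1$ and
\[
h_t(x)=\Delta_{\max\{tN(x),\,N(x)^{1/w}\}}\,\sigma(x).
\]
This is continuous in $(t,x)$, and proper because $N\circ h_t\geq N^{1/w}$. Each $h_t$ preserves $\{N\leq1\}$. Outside this set it is glued from $gf$ and $\Delta_t$, so it is locally Lipschitz with a uniform constant. Hence $(h_t)$ is a coarse homotopy from $gf$ to a map at bounded distance from the identity. The maps $r\sigma\mapsto\max\{tr,r^{1/w}\}\sigma$ do the same for $fg$.
\end{proof}

\section{Questions}\label{sec:questions}

We end with two problems that our methods leave open. The first asks for an algebraic description of the groups for which Question \ref{q:main} has a positive answer. A path of endomorphisms from the identity to zero gives a deformation of the identity to a constant.

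\begin{question}
If a simply connected nilpotent Lie group is coarsely homotopy equivalent to a Euclidean space, must such a path exist? In particular, does Corollary \ref{cor:answer} already hold in dimension $7$?
\end{question}

The proof of Proposition \ref{prop:lift} uses that the averaged equation is linear. This is why the metabelian quotient appears in \eqref{hyp}.

\begin{question}
Does Theorem \ref{thm:classification} hold without the assumption that $G$ is metabelian?
\end{question}

\appendix

\section{Smoothing and the Piola identity}\label{app}

Here we prove Lemmas \ref{lem:smoothing} and \ref{lem:piola}. The method is the centre of mass mollification of Kleiner, M\"uller and Xie \cite{KMX}, which is short to carry out for Lipschitz maps.

Let $m$ be a compactly supported probability measure on a simply connected nilpotent Lie group. Its \emph{barycentre} is the point $b$ such that $\int\log(b^{-1}y)\,dm(y)=0$. The $V_j$-component of $\log(b^{-1}y)$ is $y_j-b_j$ plus a polynomial in the components of $b$ and $y$ of smaller index. Solving layer by layer, we see that $b$ exists, is unique, and is a polynomial in finitely many moments of $m$.

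Fix a smooth compactly supported probability density $\chi$ on the source group, with $\chi(y^{-1})=\chi(y)$. For a locally bounded Borel map $f$, let $Sf(x)$ be the barycentre of the image under $f$ of the measure $\chi(y^{-1}x)\,dy$. The moments of this image have the form $\int P(f(y))\chi(y^{-1}x)\,dy$, with $P$ a polynomial. This gives the following properties.
\begin{enumerate}
\item[(i)] $Sf$ is smooth. Locally uniform bounds on $f$ give local $C^1$ bounds on $Sf$, and locally uniform convergence gives local $C^1$ convergence.
\item[(ii)] $S$ commutes with left translations of the source and of the target.
\item[(iii)] $S\phi=\phi$ for each continuous homomorphism $\phi$, by the symmetry of $\chi$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:smoothing}]
After a uniformly bounded change, we may assume that $f$ is Borel. The maps $y\mapsto f(x)^{-1}f(xy)$ are locally bounded in terms of $K$ alone. By (i) and (ii), both $d(Sf(x),f(x))$ and the norm of the derivative of $Sf$ at $x$ are bounded in terms of $K$.
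\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:piola}]
For $0<t\leq1$ put $F_t=\delta_t\circ S(\delta_t^{-1}F\delta_t)\circ\delta_t^{-1}$. By (ii),
\[
F_t(x\,\delta_ty)=F(x)\,\delta_t\big(SF^{x,t}(y)\big).
\]
So, in left-invariant frames, the derivative of $F_t$ at $x$ is $\delta_tA_t(x)\delta_t^{-1}$, where $A_t(x)$ is the derivative of $SF^{x,t}$ at $1$. By (i), $A_t(x)$ is uniformly bounded. By (i), (iii) and Pansu's theorem, $A_t(x)\to DF(x)$ for almost every $x$ as $t\to0$.

The form $\iota_X\mathrm{vol}$ is closed, because $G_\infty$ is unimodular. Its pullback by $F_t$ is $\iota_{Z_t}\mathrm{vol}$, where
\[
Z_t=\adj(\delta_tA_t\delta_t^{-1})X=t^{-1}\delta_t\big(\adj(A_t)X\big).
\]
Hence $Z_t$ is divergence free. As $t\to0$, the maps $t^{-1}\delta_t$ converge to the projection onto $V$. Moreover $\adj(DF(x))X\in V$, since $DF(x)$ is graded. So $Z_t\to\adj(DF)X$ boundedly almost everywhere, and the limit is divergence free.
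\end{proof}

\end{document}
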